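\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Simplicity and primeness]{Simplicity and primeness for interval exchange transformations and translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical translation flow in genus $g\ge2$ is prime, and that its only ergodic self-joinings are the product measure and graphs. The same holds for a typical interval exchange transformation of genus $g\geq 2$ whose permutation is not of Veech's type W. Some condition on the permutation is needed: a typical exchange of three intervals is not prime.
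\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$ and let $\lambda\in\R^d_+$. The \emph{interval exchange transformation} (i.e.t.) $f=f(\lambda,\pi)$ cuts $I=[0,\sum\lambda_a)$ into consecutive intervals $I_a$ of lengths $\lambda_a$ and puts them back in the order prescribed by $\pi$. On $I_a$ it is the translation by $(\Omega_\pi\lambda)_a$, where $\Omega_\pi$ is an antisymmetric matrix with entries $0,\pm1$. The image $H(\pi)$ of $\Omega_\pi$ has dimension $2g$, and $g$ is called the genus of $\pi$. We write $\one=(1,\dots,1)$.

Almost every i.e.t.\ is uniquely ergodic \cite{M,V1}. If $\pi$ is not a rotation, almost every i.e.t.\ is also weakly mixing. This is due to Katok and Stepin \cite{KS} for $d=3$, and to Veech \cite{V3} when $\one\notin H(\pi)$ (permutations of \emph{type W}). Avila and Forni \cite{AF} settled the remaining case, where $g\ge2$ and $\one\in H(\pi)$. It was later shown that the exceptional set has positive Hausdorff codimension \cite{AL}, and that weak mixing holds with a rate \cite{AFS,BS,F2}.

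Weak mixing says that no rotation is a factor. We are concerned here with arbitrary factors, and with joinings. An ergodic transformation or flow is \emph{prime} if its only invariant $\sigma$-algebras are the trivial one and the full one. A \emph{self-joining} is a measure on the Cartesian square which is invariant under the diagonal action and has the given measure as both marginals. The system is \emph{simple} (also called $2$-simple) if every ergodic self-joining other than the product measure is carried by the graph of an automorphism. On a non-atomic space, primeness implies weak mixing.

Veech introduced simplicity, under the name of property S, as a route to primeness, and asked whether the typical i.e.t.\ has it \cite[Question 4.9]{V2}. There are simple exchanges of three intervals \cite{dJ,FHZ}, but Chaika and Eskin \cite{CE} proved that the typical one is not simple. They asked whether it is prime, and what happens for other permutations and for translation flows. To our knowledge neither property has been established for almost every i.e.t.\ with any given permutation. We obtain both, exactly in the case that was new in \cite{AF}.

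\begin{thmA}
Let $\pi$ be an irreducible permutation of genus $g\ge2$ with $\one\in H(\pi)$. For almost every $\lambda\in\R^d_+$, $f(\lambda,\pi)$ is simple and prime.
\end{thmA}

The hypothesis holds whenever $d=2g\geq4$, for instance for $(d\ \cdots\ 2\ 1)$ with $d\ge4$ even. The typical i.e.t.\ is rigid \cite{V3}, so its spectrum is singular, and by \cite[Theorem 4]{GHR} the maps in Theorem A are simple of all orders. Being rigid, they do not have minimal self-joinings.

\subsection{Translation flows}

A translation surface is a compact Riemann surface with a non-zero abelian differential. Prescribing the orders of the zeros defines a stratum $\mathcal H(\kappa)$, which carries a Lebesgue measure class. Typical translation flows in genus $g\ge2$ are weakly mixing \cite{AF}, and the surfaces which are weakly mixing in almost every direction have been characterized in \cite{ACF}. For flows our result needs no extra hypothesis.

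\begin{thmB}
Let $\mathcal H(\kappa)$ be a stratum of genus $g\ge2$. For almost every surface in $\mathcal H(\kappa)$, the translation flow in almost every direction is simple and prime.
\end{thmB}

\subsection{Permutations of type W}

One would like to replace the hypothesis of Theorem A by the assumption that $\pi$ is not a rotation. The resulting statement is false, even for primeness alone. We say that $\pi$ has \emph{twin towers} if some Rauzy path starting at $\pi$, with matrix $B$, ends at a permutation $\pi_1$ having two letters $\alpha,\beta$ such that
\[
\Omega_{\pi_1}e_\alpha=\Omega_{\pi_1}e_\beta,\qquad (B\one)_\alpha\neq(B\one)_\beta .
\]
In other words, two Rauzy towers are homologous but have different heights. This forces $\one\notin H(\pi)$.

\begin{thmC}
Suppose that $\pi$ has twin towers. For almost every $\lambda$, $f(\lambda,\pi)$ commutes with a non-trivial measure preserving involution, and it is neither prime nor simple. In particular, almost every $f(\lambda,(3\,2\,1))$ is not prime.
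\end{thmC}

This answers the question of \cite{CE} on three intervals. Twin towers occur in every genus. Indeed, suppose that $\pi(1)=d$ and $\pi(d)=1$, and that for some $1<j<d$ the permutation fixes $j$ and preserves $\{2,\dots,j-1\}$. After the Rauzy move won by $d$, the letters $1$ and $j$ cross only $d$, and their towers have heights $2$ and $1$.

A permutation of genus one which is not a rotation becomes $(3\,2\,1)$ when adjacent intervals that move together are merged. So Theorems A and C decide every permutation with $d\le4$. They do not give a complete classification: permutations of type W without twin towers, such as $(5\,4\,3\,2\,1)$, remain open.

\subsection{Parameter exclusion}

As in the study of Chacon's map \cite{JRS} and of the rigid, simple and prime map of del Junco and Rudolph \cite{JR}, we take a pair of points generic for a joining and follow it through a sequence of towers. Here the towers cannot be designed, so we exclude parameters twice.

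The first exclusion adapts the statistical argument of \cite{AF} from single eigenvalues to whole spectral measures. This is possible because, up to a bounded factor, the spectral measure smoothed at the scale of the $n$-th towers depends only on the first $n$ steps of renormalization. (Estimating spectral measures by twisted ergodic integrals is standard, see \cite{BS,F2}.) We deduce that there are many levels at which the orbits spend most of their time in two uncorrelated cylinders. Two correlated points must visit these cylinders simultaneously, and this forces them to be close to each other in the renormalized picture.

The displacement between the two points can then change only at a sparse set of levels. The second exclusion shows that such sparse changes cannot make the displacement vary along an orbit. By ergodicity it is essentially constant, and the joining is a graph.

\subsection{Outline}

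Section 2 contains background and the statement of the main technical result, Theorem \ref{main}. Its proof takes Sections 3, 4 and 5. Theorems A and B are deduced in Sections 6 and 7, where the weak mixing theorems of \cite{AF} are used as an input. Theorem C is proved in the appendix.

\section{Background}

\subsection{Rauzy induction}

We use labelled permutations, given by a top and a bottom ordering of $d$ letters; see \cite{Y} for the facts in this subsection. Letters $a,b$ \emph{cross} if their order differs in the two rows. In that case $\Omega_{ab}=1$ if $a$ precedes $b$ in the top row and $\Omega_{ab}=-1$ otherwise. If they do not cross, $\Omega_{ab}=0$. The crossing graph of an irreducible permutation is connected.

An arrow of the Rauzy diagram with winner $a$ and loser $b$ has matrix $\Id+E_{ba}$, and the matrix of a path is the product of the matrices of its arrows. Along a path from $\pi$ to $\pi'$ with matrix $B$, lengths, heights and translation vectors $w=\Omega_\pi\lambda$ transform by
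\[
\lambda=B^*\lambda',\qquad h'=Bh,\qquad w'=Bw,\qquad \Omega_{\pi'}=B\Omega_\pi B^* .
\]
The \emph{simplex} of the path is $B^*\R^d_+$. The map $B:H(\pi)\to H(\pi')$ is symplectic for the forms $(\Omega e,\Omega e')\mapsto\langle e,\Omega e'\rangle$.

A Rauzy diagram is strongly connected, each letter wins some arrow, and some vertex is \emph{standard}: the first letter of each row is the last letter of the other. We call $\lambda$ \emph{irrational} if its coordinates are rationally independent. Then the induction never stops, the floors of the towers shrink, and each floor is visited by all towers of some later stage. Hence for every $\epsilon>0$ there is $j$ such that, for all lengths near $\lambda$, all orbit segments of length $j$ are $\epsilon$-dense.

\subsection{An induced map}

Fix a vertex $\pi$ and write $H=H(\pi)$, $\Lambda=H\cap\Z^d$. Choose loops $\gamma_-,\gamma_+$ at $\pi$ with positive matrices, such that $\gamma_-\gamma_+$ does not overlap itself, is strongly positive in the sense of \cite{AGY}, and $\gamma_+$ starts with a long piece of the expansion of a typical vector. Let $\Delta$ be the projectivized simplex of $\gamma_+$. We do not distinguish between a vector and its projective class.

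Cutting an expansion at the junction of $\gamma_-$ and $\gamma_+$ in each occurrence of $\gamma_-\gamma_+$ defines a map $T:\Delta\to\Delta$ with countably many full branches, and a locally constant cocycle $A$. Every path $\gamma_+\gamma\gamma_-$, with $\gamma$ a loop, is a concatenation of branches. Put $A_n(\lambda)=A(T^{n-1}\lambda)\cdots A(\lambda)$ and $\|B\|_0=\max(\|B\|,\|B^{-1}\|)$. Let $\FF_n$ be the $\sigma$-algebra generated by the cylinders of depth $n$. We use the following properties.
\begin{itemize}
\item[(P1)] $T$ has an ergodic invariant probability $\mu$ equivalent to Lebesgue measure, and $\mu(D\cap T^{-n}Y)\asymp\mu(D)\mu(Y)$ uniformly over $n$-cylinders $D$ and measurable sets $Y$ \cite[Lemma 2.1]{AF}. Every non-empty open set contains a cylinder.
\item[(P2)] $\int\|A\|_0^{\epsilon}\,d\mu<\infty$ for some $\epsilon>0$ \cite[Theorem 4.7]{AGY}.
\item[(P3)] The matrices $A$ are positive and send $\R^d_+$ into a fixed cone $\CC$ of vectors with comparable coordinates. Vectors in $\Delta$ also have comparable coordinates.
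\item[(P4)] The set of \emph{allowed} pairs $(a,b)$, those with $I_a\cap f^{-1}I_b\ne\emptyset$, is the same for all $\lambda\in\Delta$, and these intersections have length $\asymp|\lambda|$.
\end{itemize}
The last property holds because $\Delta$ lies in a small neighborhood of a typical vector.

The next estimate is a moment form of \cite[Lemma 3.2]{AF}; compare \cite{AL}.

\begin{lemma}\label{lines}
Let $g\ge2$. For every small $\rho>0$ there are $C,c>0$ such that, for all $h\in\CC\cap H$, $v\in H\setminus\R h$ and $n\geq0$,
\[
\int\dist(A_nv,\R A_nh)^{-\rho}\,d\mu\le Ce^{-cn}\dist(v,\R h)^{-\rho}.
\]
\end{lemma}

\begin{proof}
Let $S_n$ be the logarithm of $\dist(A_nv,\R A_nh)/\dist(v,\R h)$. By \cite[Theorem 5.1 and Lemma 3.2]{AF}, which rest on \cite{F1}, there is $\epsilon_0>0$ such that $\mu\{S_n<\epsilon_0n\}\to0$ uniformly in $v$ and $h$. Also $|S_n|\le\ln\|A_n\|_0$, and the functions $n^{-1}\ln\|A_n\|_0$ are uniformly integrable. By (P1) we can fix $N$ such that $\int S_N\,d\mu'\ge1$ for all $v,h$, whenever $\mu'$ is the law of some $T^k\lambda$ conditioned on a $k$-cylinder. By (P2) and Taylor's formula, $\int e^{-\rho S_N}d\mu'\le1-\rho/2$ for small $\rho$. Iterating gives the result.
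\end{proof}

\subsection{Zariski density}

Much finer results than the next lemma are known \cite{AMY,G}. We include a proof, based on the transvections used in those papers, in order to cover all Rauzy classes.

\begin{lemma}\label{zariski}
The matrices of the paths from $\pi'$ to $\pi''$ in a Rauzy diagram are Zariski dense in the irreducible variety of symplectic isomorphisms $H(\pi')\to H(\pi'')$. This remains true if an initial and a final segment of the path are prescribed.
\end{lemma}

\begin{proof}
It suffices to treat loops. The Zariski closure of the monoid of loops at a vertex is a group, and paths conjugate these groups to each other. Call $e\in\R^d$ \emph{active} at a vertex if $X_e:v\mapsto\langle e,v\rangle\Omega e$ belongs to the Lie algebra of this group. If an arrow has matrix $B$, then $e$ is active at its end if and only if $B^*e$ is active at its start.

Consider an arrow with winner $a$ and loser $b$. The loop along which $a$ keeps winning has matrix $\Id\pm X_{e_a}$, so $e_a$ is active. Conjugating by $\exp(\pm X_{e_a})$, we see that $e_b$ is active if and only if $e_b+e_a=B^*e_b$ is. So the set of letters $b$ with $e_b$ active is preserved by every arrow. It contains every winner, hence every letter.

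The $X_{e_b}$ act irreducibly on $H$, because the crossing graph is connected. An irreducible subalgebra of $\mathfrak{sp}(H)$ generated by such rank one maps is the whole of $\mathfrak{sp}(H)$ \cite[Lemme 5.11]{D}.
\end{proof}

We will combine this with the following remark. If $g\ge2$, and $\Theta\in\wedge^2H(\pi')$ and $\Theta'\in\wedge^2H(\pi'')^*$ are non-zero and decomposable, then
\begin{equation}\label{nonzero}
B\mapsto\Theta'(B\Theta)\quad\text{does not vanish identically on this variety.}
\end{equation}
Indeed, $\wedge^2H$ is the sum of the line of the symplectic form and a non-trivial irreducible representation, and the symplectic form is not decomposable.

\subsection{Special flows}

For $\lambda\in\Delta$ and $h\in\CC\cap H$, let $\phi_t$ be the special flow over $f(\lambda,\pi)$ with roof $h_a$ on $I_a$. It acts on $X=\bigcup I_a\times[0,h_a)$, with normalized Lebesgue measure. At \emph{level} $n$ we put
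\[
\lambda^n=(A_n^*)^{-1}\lambda,\qquad h^n=A_nh,\qquad w^n=A_nw,\qquad \tau_n=\min_ah^n_a\asymp|h^n| .
\]
The flow is also the special flow with roof $h^n$ over $f_n=f(\lambda^n,\pi)$, which is the first return map of $f$ to an initial interval $I^n$. This divides $X$ into $d$ towers. For $p\in X$, let $x_n(p)\in I^n$ be the point below $p$ in its tower. A \emph{step function} is a bounded measurable real function which, for some $n$, depends only on the tower of level $n$ containing the point and on its height there.

\begin{thm}\label{main}
Let $g\geq2$ and $h\in\CC\cap H$. Fix bounded measurable functions $F_a:[0,h_a)\to\R$ and put $F(x,t)=F_a(t)$ for $x\in I_a$. The following holds for almost every $\lambda\in\Delta$ such that the spectral measure of $F$ is continuous. Let $\nu$ be a self-joining of the flow. Suppose that there are a step function $G$ and $\eta>0$ such that
\begin{equation}\label{corr}
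\Big|\int F(p)G(q)\,d\nu'(p,q)\Big|>\eta\|G\|_2
\end{equation}
for almost every ergodic component $\nu'$ of $\nu$.
\begin{enumerate}
\item If $\nu$ is ergodic, then it is carried by the graph of a map $p\mapsto q$.
\item If $\nu$ is the relatively independent joining over a factor, then $p$ and $q$ lie on the same orbit for $\nu$-almost every $(p,q)$.
\end{enumerate}
\end{thm}

We may take $\eta$ rational. All the null sets of parameters discarded below belong to a countable family which does not depend on $\nu$ or $G$.

\section{Exclusion of spectral concentration}

Let $\sigma=\sigma_\lambda$ be the spectral measure of $F$, and let $\check\sigma$ be its reflection. Let $P_n$ be the probability density proportional to $(1+\tau_n^2\xi^2)^{-1}$, and put $\sigma_n=\sigma*P_n$.

\begin{lemma}\label{compare}
If $\lambda,\lambda'$ lie in the same $n$-cylinder, then $\sigma_\lambda*P_n\asymp\sigma_{\lambda'}*P_n$. Moreover, let $\varrho$ be the spectral measure of the periodic function obtained by reading $F$ along a periodic sequence of towers of level $n$ in which all consecutive pairs are allowed. Then $\varrho*P_n\le C\sigma_n$. The constants depend only on $\Delta$ and $\CC$.
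\end{lemma}

\begin{proof}
We have $\tau_n^{-2}\int_0^{\tau_n}(\sin(\pi t\xi)/\pi\xi)^2dt\asymp P_n(\xi)$. So for a stationary process $F(s)$ with spectral measure $\varrho$,
\[
\varrho*P_n(\xi)\asymp\tau_n^{-2}\int_0^{\tau_n}\E\Big|\int_0^te^{-2\pi i\xi s}F(s)\,ds\Big|^2dt .
\]
An orbit segment of length at most $\tau_n$ runs through at most two successive towers. Thus the right side equals $\sum p_{ab}Q_{ab}(\xi)$, where $p_{ab}$ is the frequency per unit time of passages from tower $a$ to tower $b$, and $Q_{ab}\ge0$ depends only on the $n$-cylinder. For the flow, $p_{ab}\asymp1/\tau_n$ for all allowed pairs, by (P3) and (P4). For the periodic function, $p_{ab}\le1/\tau_n$.
\end{proof}

Define
\[
W_n(\xi)=\int\frac{d(\sigma*\check\sigma)(y)}{1+\tau_n^2(\xi-y)^2}\asymp\tau_n^{-1}\,\sigma_n*\check\sigma_n(\xi).
\]
This function decreases with $n$. It changes by a bounded factor if $\xi$ moves by $O(1/\tau_n)$, or if $\lambda$ moves in its $n$-cylinder. For $v\in\Lambda$ put
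\[
r_n(v)=\dist(A_nv,\R h^n),\qquad \xi_v=\frac{\langle\lambda,v\rangle}{\langle\lambda,h\rangle}=\frac{\langle\lambda^n,A_nv\rangle}{\langle\lambda^n,h^n\rangle}.
\]
Pairing with $\lambda^n$ gives
\begin{equation}\label{xi}
|\xi_v-\xi|\le|A_nv-\xi h^n|/\tau_n\qquad\text{for all }\xi\in\R .
\end{equation}
Hence, if $r_n(v)\le1$, then $\xi_v$ varies by at most $2/\tau_n$ over the $n$-cylinder, and $|A_nv-\xi_vh^n|\le C$. So each interval of length $1/\tau_n$ contains $\xi_v$ for a bounded number of these $v$, and
\begin{equation}\label{total}
\sum_{r_n(v)\le1}W_n(\xi_v)\le C .
\end{equation}
Fix a small $\rho>0$ and let
\[
Z_n=\sum_{r_0(v)>1,\ r_n(v)\le1}r_n(v)^{-\rho}\,W_n(\xi_v).
\]
Let $Y_n$ be the supremum of $Z_n$ over the $n$-cylinder. Then $Y_0=0$ and $Z_n\le Y_n\le CZ_n$.

\begin{lemma}\label{drift}
There are $R\geq1$ and $b>0$ such that $\E(Y_{n+k}\mid\FF_n)\le\frac12Y_n+2b$ for all $n$ and all positive multiples $k$ of $R$.
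\end{lemma}

\begin{proof}
Split $Z_{n+R}$ according to whether $r_n(v)\le1$ or not. In the first part use $W_{n+R}\le W_n$, and recall that $W_n(\xi_v)$ is constant on the $n$-cylinder up to a bounded factor. By Lemma \ref{lines} and (P1), this part has conditional expectation at most $Ce^{-cR}Y_n$. In the second part $r_{n+R}(v)\ge\|A_R(T^n\lambda)\|_0^{-1}$. By (\ref{total}) this part is at most $C\|A_R(T^n\lambda)\|_0^\rho$, which has bounded conditional expectation by (P1) and (P2). For large $R$ we obtain $\E(Y_{n+R}\mid\FF_n)\le\frac12Y_n+b$, and we iterate.
\end{proof}

Put $L=8b$. A \emph{rule} assigns to each $n$-cylinder, for $n\in R\N$, a target cylinder taken from a fixed finite family. A level $n\in R\N$ is \emph{successful} if $Y_n\le L$ and $T^n\lambda$ belongs to the assigned target.

\begin{lemma}\label{success}
Fix a rule. For almost every $\lambda$ there are infinitely many successful levels, and the upper density of the union of the gaps of length greater than $Q$ between them tends to $0$ as $Q\to\infty$.
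\end{lemma}

\begin{proof}
Let $R'$ be a multiple of $R$ exceeding the depths of the targets, and condition on $\FF_n$ with $n\in R\N$. Let $p_j$ be the probability that none of the levels $n,n+R',\dots,n+(j-1)R'$ is successful, and let $y_j$ be the integral of $Y_{n+jR'}$ over this event. By Lemma \ref{drift}, (P1) and Markov's inequality,
\[
y_{j+1}\le\tfrac12y_j+2bp_j,\qquad p_j-p_{j+1}\ge c\,(p_j-y_j/L).
\]
Summing over $j<J$, the first inequality gives $\sum y_j\le2Y_n+4b\sum p_j$. The second then gives $\sum p_j\le C(1+Y_n)$. Since $p_J\leq1$ and $Jp_J\le\sum p_j$, we get $p_J\le C(1+\sqrt{Y_n})/\sqrt J$.

The variables $V_k=(Y_{kJR'})^{1/2}$ are bounded in $L^2$, and $\E(V_{k+1}\mid\FF_{kJR'})\le V_k/\sqrt2+\sqrt{2b}$. By the strong law for martingale differences, the limit superior of their Ces\`aro averages is almost surely bounded by a constant independent of $J$. By the same law, the blocks $[kJR',(k+1)JR')$ with no successful level have upper density at most $C/\sqrt J$.
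\end{proof}

Let $m_n$ be the image of the measure $\sigma_n(\xi)\,d\xi$ under the map $\xi\mapsto\xi h^n\in H/\Lambda$.

\begin{lemma}\label{noatoms}
Suppose that $\sigma$ is continuous. Suppose that along a sequence $n\to\infty$ we have $Y_n\le L$, $h^n/\tau_n\to\hat h$ and $m_n\to m$. Then $m(\theta+\R\hat h)=0$ for every $\theta\in H/\Lambda$.
\end{lemma}

\begin{proof}
It is enough to show that $m*\check m$ vanishes on each segment $[-t,t]\hat h$. Let $0<\delta<1/2$. If $n$ is large and $\xi h^n$ lies in the $\delta$-neighborhood of this segment modulo $\Lambda$, then by (\ref{xi}) there is $v\in\Lambda$ with $r_n(v)<2\delta$ and $|\xi-\xi_v|\le(t+1)/\tau_n$. So the neighborhood has $m_n*\check m_n$-measure at most
\[
C_t\sum_{r_n(v)<2\delta}W_n(\xi_v)\le C_t\Big((2\delta)^\rho L+\sum_{r_0(v)\le1}W_n(\xi_v)\Big).
\]
The points $\xi_v$ with $r_0(v)\le1$ have bounded density in $\R$, and $\sigma*\check\sigma$ has no atoms. So the last sum tends to $0$ by dominated convergence. Now let $\delta\to0$.
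\end{proof}

\section{Synchronization by two cylinders}

\subsection{Uncorrelated cylinders}

There is a vertex $\pi_1$ with letters $\alpha,\beta$ which do not cross and whose columns $\Omega e_\alpha,\Omega e_\beta$ are linearly independent. To find it, start from a standard permutation whose top row begins with $\alpha$, and take the arrow lost by $\alpha$. Afterwards $\alpha$ crosses only the winner. Since $\Omega$ has rank at least $4$, some letter $\beta$ other than the winner has a column which is not a multiple of that of $\alpha$.

For $\Theta\in\wedge^2H$, consider the function $B\mapsto(B\Theta)_{\alpha\beta}$ on symplectic isomorphisms $H\to H(\pi_1)$. These functions form a vector space of finite dimension $d_0$. By Lemma \ref{zariski} we can choose inductively paths $\gamma_1,\gamma_2,\dots$ from $\pi$ to $\pi_1$, starting with $\gamma_+$, such that no non-zero function in this space vanishes at $d_0$ of their matrices $B_1,B_2,\dots$.

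Given an $n$-cylinder and $i\geq1$, continue the induction from level $n$ along $\gamma_i$. This produces towers with heights $h'=B_ih^n$. Let $F^\alpha$ be the $h'_\alpha$-periodic function obtained by reading $F$ along the tower $\alpha$ repeatedly, and define $F^\beta$ likewise. We call the $n$-cylinder, or the level $n$, \emph{$(i,M)$-good} if
\begin{equation}\label{good}
\Big\|\frac1M\sum_{j<M}F^\alpha(\cdot+jh'_\beta)\Big\|\le\eta,\qquad
\Big\|\frac1M\sum_{j<M}F^\beta(\cdot+jh'_\alpha)\Big\|\le\eta ,
\end{equation}
where the norm is the quadratic mean over a period.

\begin{lemma}\label{goodlevels}
If $\sigma_\lambda$ is continuous, there is $i_0$ such that every large $n$ with $Y_n\le L$ is $(i,M)$-good for some $i,M\le i_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of levels as in Lemma \ref{noatoms} such that, for each $(i,M)$, only finitely many of them are $(i,M)$-good. Let $E_i$ be the set of $\theta\in H/\Lambda$ for which there is $t\in\R$ such that the $\alpha$ and $\beta$ coordinates of $B_i(\theta+t\hat h)$ are integers. On the lift of $E_i$ to $H$, the linear form $\theta\mapsto(B_i(\theta\wedge\hat h))_{\alpha\beta}$ takes countably many values. By (\ref{nonzero}) and the choice of the $B_i$, any $d_0$ of these forms have common kernel $\R\hat h$. So any $d_0$ of the sets $E_i$ intersect in countably many cosets of $\R\hat h$. Lemma \ref{noatoms} gives $\sum_im(E_i)\le d_0\,m(H/\Lambda)$, hence $m(E_i)\to0$.

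Fix $i$. Let $m'_n$ be the image of the spectral measure of $F^\alpha$ under $\xi\mapsto\xi h^n$, and let $m'$ be a limit point of the $m'_n$. It is carried by $\{(B_i\theta)_\alpha\in\Z\}$. The word $\alpha\alpha$ occurs for some lengths in the simplex of $\gamma_i$, which lies in $\Delta$. So Lemma \ref{compare} applies to $F^\alpha$, and shows that the convolution of $m'$ with the Cauchy distribution on $\R\hat h$ is at most $Cm$. As $E_i$ is invariant under $\R\hat h$, we get $m'(E_i)\le Cm(E_i)$, with $C$ independent of $i$.

The square of the first norm in (\ref{good}) is
\[
\int\Big|\frac1M\sum_{j<M}e^{2\pi\sqrt{-1}\,j(B_i\theta)_\beta}\Big|^2dm'_n(\theta).
\]
As $n\to\infty$ along a subsequence and then $M\to\infty$, it tends to $m'\{(B_i\theta)_\beta\in\Z\}\le m'(E_i)$. The second norm is treated in the same way. Taking $i$ with $Cm(E_i)<\eta^2$, and then $M$ large, we reach a contradiction.
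\end{proof}

\subsection{The targets}

We now build i.e.t.'s whose orbits stay for long periods in $\alpha$ or in $\beta$, and are essentially determined by the order of these periods.

Consider $f'=f(\lambda',\pi_1)$, with translation vector $w'$, such that
\begin{equation}\label{cyl}
\lambda'_\alpha>|w'_\alpha|>0,\qquad\lambda'_\beta>|w'_\beta|>0 .
\end{equation}
Such vectors exist, because $w'_\alpha$ and $w'_\beta$ do not depend on $\lambda'_\alpha,\lambda'_\beta$. An \emph{$\alpha$-run} is a maximal string of consecutive letters $\alpha$ in an itinerary. It begins with a visit to $I_\alpha\setminus f'(I_\alpha)$. The \emph{run sequence} of an orbit is the sequence in $\{\alpha,\beta\}$ listing its $\alpha$-runs and $\beta$-runs in order.

Let $\gamma'$ be a path from $\pi_1$ to a standard permutation $\pi_2$, which starts with a long piece of the expansion of a typical vector satisfying (\ref{cyl}). Let $B'$ be its matrix and $\zeta$ the last top letter of $\pi_2$. If the initial piece is long enough, the following holds for all $\lambda'$ in the simplex of $\gamma'$.
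\begin{itemize}
\item The inequalities (\ref{cyl}) hold, and the signs of $w'_\alpha,w'_\beta$ are fixed.
\item The base $I''$ of the towers of $\gamma'$ lies in the first interval of $f'$ and of its inverse, and to the left of $I_\alpha\cap f'I_\alpha$ and of $I_\beta\cap f'I_\beta$.
\item Each tower $a$ carries a fixed word in $\alpha,\beta$, listing the runs which begin in it, and both symbols occur in this word.
\end{itemize}
(The word is well defined because each floor lies in a single interval of $f'$ and of its inverse.) Let $n_\alpha(a),n_\beta(a)$ be the numbers of occurrences of the two symbols.

Consider a point in $I_\alpha\cap f'I_\alpha$. Each $\alpha$-run jumps over it once, in the direction of $w'_\alpha$. A letter $b\ne\alpha$ jumps over it with sign $\Omega_{b\alpha}$. An orbit segment from $I''$ to $I''$ has algebraically no jumps, so $n_\alpha(a)=\pm(B'\Omega e_\alpha)_a$, with a sign independent of $a$. The same holds for $\beta$. Thus
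\[
\kappa(a):=n_\alpha(a)n_\beta(\zeta)-n_\beta(a)n_\alpha(\zeta)=\pm\big(B'(\Omega e_\alpha\wedge\Omega e_\beta)\big)_{a\zeta}.
\]
By Lemma \ref{zariski} and (\ref{nonzero}), we can choose the rest of $\gamma'$ so that, for $a,b\ne\zeta$,
\begin{equation}\label{kappa}
\kappa(a)\ne0,\qquad\qquad\kappa(a)=\kappa(b)\iff\Omega_{\pi_2}(e_a-e_b)\in\Z\,\Omega_{\pi_2}e_\zeta .
\end{equation}
Here we use that $\zeta$ crosses every other letter, so that its column has entries $\pm1$ off the diagonal. Since $g\ge2$, $\kappa$ is not constant on the letters $a\ne\zeta$.

Let $f''=f(\lambda'',\pi_2)$ be the map induced on $I''$, and put $\ell=\sum_{a\ne\zeta}\lambda''_a$. For a large integer $N'$, let $O'$ be the open set of $\lambda'$ in the simplex of $\gamma'$ with $N'\ell<\lambda''_\zeta<(N'+1)\ell$. On its last interval $f''$ is $x\mapsto x-\ell$. Its itineraries consist of isolated letters $a\ne\zeta$, the \emph{defects}, separated by strings of $N'$ or $N'+1$ letters $\zeta$.

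\begin{lemma}\label{decode}
If $N'$ is large, any finite piece of the run sequence determines, away from its ends, the positions of the defects up to a bounded error and the value of $\kappa$ at each of them.
\end{lemma}

\begin{proof}
Give the symbol $\alpha$ the weight $n_\beta(\zeta)$ and the symbol $\beta$ the weight $-n_\alpha(\zeta)$. The word of the tower $a$ has total weight $\kappa(a)$, and that of $\zeta$ has total weight $0$. Let $Q$ be the length of the word of $\zeta$, and consider the weights of all windows of $Q$ consecutive symbols. A window inside a string of $\zeta$'s has weight $0$. The windows meeting the word of a defect $a$ form a cluster of diameter bounded independently of $N'$. By telescoping, their weights add up to $Q\kappa(a)\ne0$. For large $N'$ the distance between clusters exceeds their diameter, so they can be recognized.
\end{proof}

Fix such an $N'$. For $\lambda'\in O'$ and $N\geq1$ put
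\[
\lambda'(N)=\lambda'+N|w'_\alpha|e_\alpha+N|w'_\beta|e_\beta .
\]
This is a unimodular linear change of variables which leaves $w'_\alpha,w'_\beta$ unchanged. For the corresponding i.e.t., delete a subinterval of length $N|w'_\alpha|$ from the intersection of $I_\alpha$ with its image. Each $\alpha$-run visits the deleted interval exactly $N$ times. Do the same for $\beta$. After the gaps are closed, the map induced on the remainder is $f'$. So the itineraries of $f(\lambda'(N),\pi_1)$ are those of $f'$ with every run lengthened by $N$. Moreover, the first return map to $I''$ is still $f''$.

For each $(i,M)$ we fix a large $N=N(i,M)$, specified in the next proof, and a target cylinder contained in the open set $\{B_i^*\lambda'(N):\lambda'\in O'\}\subset\Delta$. For each $i_0$ we define a rule. If a cylinder is $(i,M)$-good for some $i,M\le i_0$, it receives the target of the first such pair. Otherwise it receives the target of $(1,1)$.

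From now on $\lambda$ satisfies Lemma \ref{success} for all these rules, $\sigma_\lambda$ is continuous, and we use the rule given by the $i_0$ of Lemma \ref{goodlevels}.

\subsection{Synchronization}

We call a compact subset of $\Delta$ \emph{irrational} if all its elements are. Such sets can have measure arbitrarily close to $1$.

\begin{lemma}\label{sync}
There is $K\in\N$ such that for $\nu$-almost every $(p,q)$ and every irrational compact set $\KK$,
\[
\min_{|k|,|k'|\le K}\frac{|f_n^{k'}x_n(q)-f_n^kx_n(p)|}{|\lambda^n|}\to0
\]
as $n\to\infty$ through the successful levels with $T^n\lambda\in\KK$.
\end{lemma}

\begin{proof}
We may assume that all the levels considered are $(i,M)$-good with the target of one fixed pair $(i,M)$, and that $T^n\lambda$ converges in $\KK$. Let $(p,q)$ be a pair whose forward and backward ergodic averages of $F\otimes G$ and $1\otimes G^2$ converge to the integrals over an ergodic component satisfying (\ref{corr}). Fix any $t_0$. Then the averages over time intervals of length at least $\tau_n$ inside $J_n=[-t_0\tau_n,t_0\tau_n]$ converge uniformly to the same limits. We code the orbits by the towers at the end of $\gamma_i$, with heights $h'=B_ih^n$.

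\emph{Step 1. For large $n$, an $\alpha$-run of one point and a $\beta$-run of the other overlap in $J_n$ for a time less than $M(h'_\alpha+h'_\beta)+h'_\alpha+h'_\beta$.} Suppose that $p$ is in an $\alpha$-run and $q$ in a $\beta$-run for this long; the other case is symmetric. Over this period $F(\phi_sp)$ is a translate of $F^\alpha$, and $G(\phi_sq)$ is $h'_\beta$-periodic. So the average of their product over $[t,t+Mh'_\beta]$ equals the average over $[t,t+h'_\beta]$ of
\[
G(\phi_sq)\cdot\frac1M\sum_{j<M}F(\phi_{s+jh'_\beta}p).
\]
As $t$ ranges over an interval of length $h'_\alpha$, (\ref{good}) provides a value of $t$ for which the second factor has quadratic mean at most $\eta$ on $[t,t+h'_\beta]$. By the Cauchy--Schwarz inequality the average is at most $\eta\|G\|_2+o(1)$ in absolute value. This contradicts (\ref{corr}).

\emph{Step 2. The two run sequences agree on $J_n$, away from its ends.} In this step the constants depend on $i,M,\gamma'$ but not on $N$ or $t_0$. Every tower of $\gamma'$ contains the beginning of runs of both types. Hence the time axis of each point splits into alternating $\alpha$-blocks and $\beta$-blocks, where an $\alpha$-block consists of a bounded number $j\ge1$ of $\alpha$-runs and of bounded strings of other letters. It lasts $jNh'_\alpha+O(\tau_n)$, and similarly for $\beta$. By Step 1, blocks of opposite types of $p$ and $q$ overlap for a time $O(\tau_n)$. We take $N$ large compared with these constants. Then the blocks of $p$ and $q$ correspond to each other, with endpoints within $O(\tau_n)$, and corresponding blocks contain the same number of runs.

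\emph{Step 3.} Let $x_0,x_1,\dots$ and $y_0,y_1,\dots$ be the successive visits of the two orbits to $[0,\ell)\subset I''\subset I^n$. These visits are the defects. Regard $\kappa$ as a piecewise constant function on the circle $\R/\ell\Z$. By Step 2 and Lemma \ref{decode}, we can number the visits so that $x_0,y_0$ occur at times $O(\tau_n)$, with a constant independent of $t_0$, and
\[
\kappa(x_j)=\kappa(y_j),\qquad0\le j\le j_0 .
\]
Here $j_0$ is as large as we wish, provided $t_0$ and then $n$ are large. The return map to $[0,\ell)$ is $x\mapsto x+w''_a \bmod\ell$ on the interval $a$, and $w''_\zeta=-\ell$. By (\ref{kappa}), $y_j-x_j \bmod\ell$ is therefore independent of $j\leq j_0$.

Rescale so that $\ell=1$. The vectors $\lambda''$ converge to an irrational vector, so the points $x_j$ become dense as $j_0,n\to\infty$. Any limit point $u$ of $y_0-x_0$ is thus a period of the limiting function $\kappa$. This function is not constant, so translation by $u$ permutes a finite non-empty set of discontinuities. Hence $u$ is rational, and modulo $1$ it is a sum of some of the $\lambda''_a$, $a\ne\zeta$. Irrationality forces $u\in\Z$.

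So $y_0-x_0$ is within $o(\ell)$ of $0$ or of $\pm\ell$. In the second case, replace the smaller of the two points, say $x_0$, by its $f''$-preimage $x_0+\ell$. The resulting points are iterates of $x_n(p)$ and $x_n(q)$ under $f_n$, of order bounded in terms of $(i,M)$. Only finitely many pairs $(i,M)$ are in use, and this gives $K$.
\end{proof}

\section{Exclusion of sparse chains}

Let $\Lambda^*$ be the lattice of linear forms on $H$ which are integral on $\Lambda$. For $e\in\Lambda^*$, let $|e|_j$ be the norm of $e\circ A_j^{-1}\in\Lambda^*$. We normalize the norm so that non-zero elements of $\Lambda^*$ have norm at least $1$. If $\KK$ is an irrational compact set and $e\ne0$, then
\begin{equation}\label{dioph}
\inf_{\lambda\in\KK}|e(\Omega\lambda)|/|\lambda|>0 .
\end{equation}

\begin{lemma}\label{chains}
For every $C_0$ there are $\epsilon,c,C>0$ with the following property. Let $\mathcal E_m$ be the set of $\lambda\in\Delta$ for which there exist $h\in\CC\cap H$ and $D_0,\dots,D_m\in\Lambda^*$ such that $D_m=0$,
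\[
D_j\ne0\ \text{ and }\ |D_j(h)|\le C_0|A_jh|\ \text{ for }j<m,\qquad\sum_{j<m}\ln(1+|D_{j+1}-D_j|_j)\le\epsilon m .
\]
Then $\mu(\mathcal E_m)\le Ce^{-cm}$.
\end{lemma}

\begin{proof}
Let $P$ be the matrix of a branch of $T$. Its Perron vector $v$ lies in $H$, since $H$ is invariant and contains positive vectors. By Lemma \ref{zariski} there are $2g$ words in the branches whose matrices send $v$ to a basis of $H$. Precede each of them by many copies of the chosen branch, so that all have the same large length $Q$. The resulting matrices $M_1,\dots,M_{2g}$ expand $\CC$ by a large factor, and map it close to these basis directions. So, for large $Q$,
\begin{equation}\label{forbid}
\text{for each }e\in\Lambda^*\setminus\{0\}\text{ there is }i\text{ with }|e(M_ih)|>C_0|h|\text{ for all }h\in\CC\cap H .
\end{equation}

Put $\hat D_j=D_j\circ A_j^{-1}$ and $\hat\delta_j=(D_{j+1}-D_j)\circ A_j^{-1}$. For every $t>2g$, the number of possible sequences $(\hat\delta_j)$ is at most
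\[
e^{t\epsilon m}\Big(\sum_{e\in\Lambda^*}(1+|e|)^{-t}\Big)^m .
\]
Taking $t=\epsilon^{-1/2}$, this is at most $e^{\epsilon'm}$, where $\epsilon'\to0$ as $\epsilon\to0$.

Fix one such sequence. We have $\hat D_m=0$ and $\hat D_j=\hat D_{j+1}\circ A(T^j\lambda)-\hat\delta_j$. So $\hat D_j$ is determined by the branches used at times $j,\dots,m-1$. Among the blocks $[j-Q,j)$ with $j\in Q\N$ and $Q\le j<m$, at least $m/Q-1-\epsilon m/\ln2$ contain no non-zero $\hat\delta$. For such a block,
\[
|\hat D_j(A_Q(T^{j-Q}\lambda)\,A_{j-Q}h)|=|D_{j-Q}(h)|\le C_0|A_{j-Q}h| .
\]
By (\ref{forbid}), one of our $2g$ words, determined by $\hat D_j$, cannot occur in the block. Reveal the branches in reverse order. By (P1), the forbidden word has conditional probability bounded below. So the given sequence accounts for measure at most $Ce^{-c'm}$, with $c'>0$ independent of $\epsilon$ when $\epsilon$ is small. Choose $\epsilon$ so that $\epsilon'<c'$.
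\end{proof}

For large $j$, let $j^-$ be the last successful level not exceeding $j$. Given $(p,q)$, let $(k,k')$ be the first pair, in a fixed order, which realizes the minimum in Lemma \ref{sync} at the level $n=j^-$. Put
\[
p_j=f_n^kx_n(p),\qquad q_j=f_n^{k'}x_n(q),\qquad u_j=q_j-p_j .
\]
Writing $p=\phi_tp_j$ and $q=\phi_{t'}q_j$, put $s_j=t'-t$. Then $|s_j|\le C_0\tau_j/2$ for an integer $C_0$ depending on $K$.

If $x,x'\in I$ lie on one orbit of $f$, count with sign the visits to each $I_a$ on the way from $x$ to $x'$. This defines an element $[x,x']\in\Lambda^*$. Its value at $w$ is $x'-x$. Since $h\in H$, its value at $h$ is defined, and equals the flow time from $x$ to $x'$. Let
\[
\delta_j=\delta_j(p,q)=[q_j,q_{j+1}]-[p_j,p_{j+1}],\qquad\text{so that}\quad\delta_j(w)=u_{j+1}-u_j .
\]

\begin{lemma}\label{sparse}
For $\nu$-almost every $(p,q)$, the Ces\`aro averages of $\ln(1+|\delta_j|_j)$ tend to $0$, and $u_j/|\lambda^{j^-}|\to0$ along a set of density one.
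\end{lemma}

\begin{proof}
Let $n<n'$ be consecutive successful levels. In the gap $[n,n')$ only $\delta=\delta_{n'-1}$ can be non-zero. The points $p_{n'},q_{n'}$ are within $K+1$ returns to $I^{n'}$ of $p,q$. Hence $|\delta|_n\le C\|A_{n'-n}(T^n\lambda)\|$, and
\begin{equation}\label{cost}
\ln(1+|\delta|_{n'-1})\le C\sum_{n\le j<n'}\ln\|A(T^j\lambda)\|_0 .
\end{equation}
Given $Q$ and an irrational compact set $\KK$, call the gap \emph{tame} if $n'-n\le Q$, the matrices $A(T^j\lambda)$ in it have norm at most $Q$, and $T^n\lambda,T^{n'}\lambda\in\KK$. By Lemma \ref{success} and Birkhoff's theorem, the union of the other gaps has arbitrarily small upper density for suitable $Q$ and $\KK$.

On tame gaps, $|\delta|_n$ is bounded, and $u_n,u_{n'}=o(|\lambda^n|)$ by Lemma \ref{sync}. Since $(\delta\circ A_n^{-1})(\Omega\lambda^n)=u_{n'}-u_n$, (\ref{dioph}) shows that $\delta=0$ for large $n$. The remaining gaps contribute arbitrarily little to the Ces\`aro averages, by (\ref{cost}) and Birkhoff's theorem for the truncations of the integrable function $\ln\|A\|_0$.
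\end{proof}

\begin{lemma}\label{invariant}
There are an irrational compact set $\KK$ and a sequence $n\to\infty$ along which $T^{n^-}\lambda\in\KK$, $u_n/|\lambda^{n^-}|\to0$ in $\nu$-measure, and $(u_n,s_n)$ coincides with an invariant function $(\bar u_n,\bar s_n)$ outside a set of $\nu$-measure tending to $0$.
\end{lemma}

\begin{proof}
Let $\epsilon$ and $\mathcal E_m$ be given by Lemma \ref{chains} for our $C_0$. Fix $m_0$ with $\sum_{m\ge m_0}\mu(\mathcal E_m)<1/4$, and let $\epsilon_1=\frac12\min(\epsilon,\ln2/m_0)$. Let $\mathcal G_n$ be the set of pairs whose orbits avoid the point $0\in I$ and which satisfy
\[
\sum_{n\le j<m}\ln(1+|\delta_j|_j)\le\epsilon_1(m-n)\qquad\text{for all }m>n .
\]
If a non-negative sequence has Ces\`aro averages tending to $0$, the maximal inequality shows that such a condition fails only for a set of $n$ of density zero. By Lemma \ref{sparse} and dominated convergence, along a set of $n$ of density one we have $\nu(\mathcal G_n)\to1$ and $u_n/|\lambda^{n^-}|\to0$ in measure. By Birkhoff's theorem and Lemma \ref{success}, for a suitable $\KK$, the levels with $T^n\lambda\notin\bigcup_{m\ge m_0}\mathcal E_m$ and $T^{n^-}\lambda\in\KK$ have positive lower density. We take our sequence in the intersection of these two sets of levels.

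Suppose that $(p,q)$ and $(p',q')=(\phi_tp,\phi_tq)$ both belong to $\mathcal G_n$. Put $D_j=[q_j,q'_j]-[p_j,p'_j]$. Then
\begin{gather*}
D_j(w)=u_j(p',q')-u_j(p,q),\qquad D_j(h)=s_j(p,q)-s_j(p',q'),\\
D_{j+1}-D_j=\delta_j(p',q')-\delta_j(p,q).
\end{gather*}
For large $j$, the orbit segments from $p$ to $p'$ and from $q$ to $q'$ miss $I^{j^-}$. Then $p_j=p'_j$ and $q_j=q_j'$, so $D_j=0$.

If $D_n\ne0$, let $m>n$ be the first index with $D_m=0$. Then
\[
\ln2\le\sum_{n\le j<m}\ln(1+|D_{j+1}-D_j|_j)\le2\epsilon_1(m-n).
\]
So $m-n\ge m_0$. Since $|D_j(h)|\le C_0|h^j|$, the forms $D_j\circ A_n^{-1}$ and the vector $h^n$ show that $T^n\lambda\in\mathcal E_{m-n}$. This contradicts the choice of $n$.

Hence $D_n=0$, and $(u_n,s_n)$ is constant on the intersection of $\mathcal G_n$ with each orbit. By the ergodic theorem it coincides almost everywhere on $\mathcal G_n$ with an invariant function.
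\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We let $n\to\infty$ along the sequence of Lemma \ref{invariant}.

(1) By ergodicity, $\bar s_n$ is a constant. The law of $q_n$ has bounded density with respect to normalized Lebesgue measure on $I^{n^-}$, and $u_n=o(|\lambda^{n^-}|)$ in measure. So, with probability tending to $1$, the points $p_n$ and $q_n$ run through the same towers of level $n^-$ for $K+1$ returns in both directions of time. In that case $\phi_{s_n}p=\phi_{t'}p_n$ and $q=\phi_{t'}q_n$ differ by a horizontal translation of length $|u_n|$. Thus $q$ is the limit in measure of $\phi_{\bar s_n}p$, and it is a function of $p$.

(2) Let $p_1,p_2,p_3$ be conditionally independent over the factor. Their joint law is exchangeable, and each pair has law $\nu$. Write $u_{ij}=u_n(p_i,p_j)$. This number differs from $x_{n^-}(p_j)-x_{n^-}(p_i)$ by $e(w^{n^-})$, where $e$ ranges over a finite subset of $\Lambda^*$ independent of $n$. So $u_{ij}+u_{ji}$ and $u_{ij}+u_{jk}-u_{ik}$ are also of the form $e(w^{n^-})$ with $e$ bounded. They are $o(|\lambda^{n^-}|)$ in measure, so by (\ref{dioph}) they vanish with probability tending to $1$. On that event the relations $u_{ij}\geq0$ define a total preorder on the three indices. We write $i\prec j$ for $u_{ij}>0$.

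The conditional probability, given $p_1$, that $\pm\bar u_n(p_1,p_2)>0$ is an invariant function of $p_1$. It is therefore a constant $a^\pm$. By symmetry, $a^-=a^++o(1)$. Put $a=a^+$. By conditional independence,
\[
\Pr(1\prec2,\ 1\prec3)=a^2+o(1),\qquad\Pr(2\prec1\prec3)=a^2+o(1).
\]
Up to probability $o(1)$, the first event contains the disjoint events $1\prec2\prec3$ and $1\prec3\prec2$. Each of them has the probability of the second event, by exchangeability. So $a^2\ge2a^2-o(1)$, and $a\to0$. Hence $\nu\{u_n=0\}\to1$. When $u_n=0$, the points $p$ and $q$ lie on one orbit.
\end{proof}

\section{Simplicity and primeness for interval exchange transformations}

\begin{proof}[Proof of Theorem A]
For almost every $\lambda$, $f=f(\lambda,\pi)$ is uniquely ergodic, it is weakly mixing by \cite[Theorem A]{AF}, and its Rauzy expansion contains $\gamma_-\gamma_+$ infinitely often. Let $\phi_t$ be the suspension of $f$ with constant roof $\one\in H(\pi)$. At each occurrence of $\gamma_-\gamma_+$, it is represented as a special flow with lengths in $\Delta$ and an integer roof in $\CC\cap H$.

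Call \emph{test function} a function on $I$ which, at one of these stages, takes a constant rational value on each floor and has zero sum along each tower. By unique ergodicity, test functions are dense among the real $L^2$ functions of zero mean. We lift functions on $I$ to the suspension by making them constant on the fibers. The only eigenfunctions of the suspension are the characters of the fiber coordinate, so lifts of functions of zero mean have continuous spectral measure. There are countably many initial paths, and countably many test functions for each. So, for almost every $\lambda$, the conclusion of Theorem \ref{main} holds for all test functions $F$.

Let $\nu$ be an ergodic self-joining of $f$ other than the product. There are test functions $F,G$ with $\int F\otimes G\,d\nu\ne0$. The suspension of $\nu$, in which the two fiber coordinates are equal, is an ergodic self-joining of the flow. It satisfies (\ref{corr}) for some $\eta>0$. By Theorem \ref{main}(1), the second coordinate is a function of the first, and so the same is true for $\nu$. Exchanging the coordinates shows that this function is invertible. Thus $f$ is simple.

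Now consider a non-trivial factor of $f$. Take a real function $\psi$, measurable for the factor, with zero mean and $\|\psi\|_2=1$. Take a test function $F$ with $\|F-\psi\|_2<1/10$. Let $\nu$ be the relatively independent joining of the flow over the suspension of the factor. Almost every ergodic component $\nu'$ is a self-joining for which $\psi(p)=\psi(q)$ almost surely. Hence $\int F\otimes F\,d\nu'>3/4>\frac12\|F\|_2$.

By Theorem \ref{main}(2), $q=\phi_sp$ almost surely. The flow is aperiodic, so $s$ is an invariant function of $(p,q)$, and is constant on each ergodic component. For this constant we have $\psi\circ\phi_s=\psi$. Since $\psi$ has continuous spectral measure, $s=0$. So $\nu$ is the diagonal joining, and the factor is the full $\sigma$-algebra.
\end{proof}

\section{Translation flows}

\begin{thm}\label{flows}
Let $\pi$ have genus $g\ge2$ and let $h\in H(\pi)\cap\R^d_+$. For almost every $\lambda$, if the special flow over $f(\lambda,\pi)$ with roof $h$ is weakly mixing, then it is simple and prime.
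\end{thm}

\begin{proof}
We repeat the proof of Theorem A with the following test functions. At some stage, cut each tower into finitely many horizontal strips of equal height. Assign rational values to the strips, with zero sum in each tower. These functions form a countable family for each initial path, and they are dense among the real $L^2$ functions of zero mean. Weak mixing makes the spectral measures of all functions of zero mean continuous. Theorem \ref{main} now applies directly to the self-joinings of the flow, and the two arguments above are unchanged.
\end{proof}

\begin{proof}[Proof of Theorem B]
The special flow is weakly mixing for almost every $(\lambda,h)$ with $h\in H(\pi)\cap\R^d_+$ \cite[Theorem 7.1]{AF}. The failure of simplicity or primeness is witnessed by a self-joining subject to Borel conditions, so it defines an analytic, hence measurable, set of parameters. By Theorem \ref{flows} and Fubini's theorem, the flow is simple and prime for almost every $(\lambda,h)$.

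Zippered rectangles \cite{V1} give local coordinates $(\lambda,h,a)$ on almost all of each stratum. They respect the Lebesgue measure class and identify the vertical flow with this special flow. So the vertical flow of almost every surface is simple and prime. The measure class is invariant under rotations, and Fubini's theorem concludes the proof.
\end{proof}

\appendix
\section{Twin towers}

Suppose that $\pi$ has twin towers, and name the letters so that $r=(B\one)_\beta-(B\one)_\alpha>0$. Let $U$ be the Koopman operator of $f$. Towers of different heights were used by Chaika and Eskin \cite{CE} to obtain weak limits like the first one below. We need to control the square of the same power as well.

\begin{lemma}\label{half}
For almost every $\lambda$ and every $m\ge1$, there is a sequence of positive multiples $k$ of $r$ along which, in the weak operator topology,
\[
U^k\to\tfrac12(\Id+U^{-mr}),\qquad U^{2k}\to U^{-mr}.
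\]
\end{lemma}

\begin{proof}
Rauzy matrices permute Veech's finite spanning sets of the spaces $\ker\Omega$ \cite[\S4.4]{AF}. So along paths from $\pi$, the pair formed by the vertex and by the height vector modulo $H$ takes finitely many values. Each value can be reached from any other, since a power of each loop acts trivially modulo $H$. By (P1), almost every expansion arrives infinitely often at $\pi_1$ with $h_\beta-h_\alpha=r$, at the end of a fixed path with positive matrix, and then continues along any prescribed finite path. At these times the heights $h_a$ are uniformly comparable, and we can prescribe an open set of directions for the lengths.

Choose a letter $b$ which crosses $\alpha$, and hence $\beta$. Up to reflection, $b$ follows both in the top row and precedes both in the bottom row. The letters $\alpha,\beta$ do not cross. Let $N'$ be large and let $N$ be a large multiple of $2r$. Consider the degenerate lengths
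\[
\lambda_\alpha=N,\qquad\lambda_\beta=m,\qquad\lambda_b=N'(N+m)+1,
\]
all the others being zero. The corresponding map is a periodic rotation, and its return map to $[0,N+m)$ is $x\mapsto x+1 \bmod(N+m)$. Its itinerary is a cyclic word $z^NE$, where $z=\alpha b^{N'}$ and $E$ consists of $m$ copies of $\beta b^{N'}$ and one extra $b$. Measuring words by the total height of their towers, we have
\[
|E|=m|z|+mr+h_b .
\]
For lengths close enough to the degenerate ones, trimming a unit interval gives the base of a Rokhlin tower for $f$ of height $N|z|+|E|$ and measure as close to $1$ as we like. Its points follow the periodic itinerary for two periods in both directions.

Let $k=N|z|/2$, and let $x$ be at position $t$ in $z^N$. We compare floors of the Rauzy towers at $\pi_1$, disregarding a set of positions of proportion $O(m/N+1/N')$. If $t<k$, then $f^kx$ is in the same floor as $x$. If $t>k$, then $f^kx$ is at position $t-k-|E|$ in the next copy of $z^N$. This is congruent to $t-mr-h_b$ modulo $|z|$. Inside $b^{N'}$ a shift by $h_b$ does not change the floor, so $f^kx$ is in the same floor as $f^{-mr}x$. In both halves, $f^{2k}x$ is at position $t-|E|$ in the next copy, so it too is in the same floor as $f^{-mr}x$.

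Let $N,N'\to\infty$, using later and later times of the induction. The diameters of the floors tend to $0$. The sets $\{t<k\}$ are asymptotically invariant and their measures tend to $1/2$, so by ergodicity their indicator functions tend weakly to $1/2$. Both limits follow by testing on continuous functions.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $f$ ergodic and satisfying Lemma \ref{half}. By Rokhlin's lemma, $U^r$ has approximate eigenvectors for every number of modulus $1$.

\emph{An involution.} Let $\epsilon=1/100$. Let $F_1,F_2,\dots$ be dense in $L^2$, with $\|F_1\|=1$ and $\|U^rF_1+F_1\|<\epsilon/2$. We construct positive multiples $s_j$ of $r$, starting from $s_1=r$, such that for $i\le j$
\[
\|U^{2s_j}F_i-F_i\|<2^{1-j}\epsilon,\qquad\|U^{s_{j+1}}F_i-U^{s_j}F_i\|<2^{1-j}\epsilon .
\]
Given $s_j$ satisfying the first inequality, apply Lemma \ref{half} with $mr=2s_j$. Along the resulting sequence, $U^{2(s_j+k)}\to\Id$ weakly, hence strongly. Moreover, for every $F$,
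\[
\|U^{s_j+k}F-U^{s_j}F\|^2\to\|F\|^2-\operatorname{Re}\langle U^{-2s_j}F,F\rangle=\tfrac12\|U^{2s_j}F-F\|^2 .
\]
So we can take $s_{j+1}=s_j+k$ with $k$ far along the sequence.

The operators $U^{s_j}$ converge strongly to an operator whose square is $\Id$. It is therefore the Koopman operator of a measure preserving involution $S$ commuting with $f$. Since $\|F_1\circ S+F_1\|<3\epsilon$, $S$ is not the identity. The $S$-invariant sets form a proper factor, which is non-trivial because the measure has no atoms. So $f$ is not prime.

\emph{A joining which is not a graph.} Identify self-joinings with Markov operators, and let $\WW$ be the weak closure of $\{U^k:k\in r\Z\}$. By Lemma \ref{half}, $\WW$ contains the midpoint of any two of these powers, so it is convex. It is a Polish space in the strong operator topology.

Let $\Phi=F\otimes G$ with $F,G$ bounded and real. For $\nu\in\WW$, the variance of $\int\Phi\,d\nu'$ over the ergodic components $\nu'$ of $\nu$ equals
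\[
\inf_N\Big\|\frac1N\sum_{j<N}\Phi\circ(f\times f)^j\Big\|^2_{L^2(\nu)}-\Big(\int\Phi\,d\nu\Big)^2 .
\]
It is weakly upper semicontinuous, so the set where it is less than a given $\delta>0$ is strongly open. This set is also strongly dense. Indeed, each element of $\WW$ is a weak limit of a sequence of powers. By Mazur's lemma it is a strong limit of convex combinations of tails of that sequence, and for those the variance tends to $0$.

By Baire's theorem, applied to countably many $\Phi$ and $\delta$, the ergodic joinings are strongly dense in $\WW$. Take a unit vector $F$ of zero mean with $U^rF$ close to $\sqrt{-1}\,F$, and an ergodic $J\in\WW$ with $JF$ close to $\frac12(F+U^rF)$. Then $\|JF\|$ is close to $1/\sqrt2$. So $J$ is neither the product joining nor a graph, and $f$ is not simple.
\end{proof}

\begin{thebibliography}{AMY}

\bibitem[ACF]{ACF} F. Arana-Herrera, J. Chaika, G. Forni, \emph{Weak mixing in rational billiards}, arXiv:2410.11117.

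\bibitem[AF]{AF} A. Avila, G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007), 637--664. Numbering refers to the arXiv version of June 2004.

\bibitem[AFS]{AFS} A. Avila, G. Forni, P. Safaee, \emph{Quantitative weak mixing for interval exchange transformations}, Geom. Funct. Anal. 33 (2023), 1--56.

\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel, J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006), 143--211.

\bibitem[AL]{AL} A. Avila, M. Leguil, \emph{Weak mixing properties of interval exchange transformations and translation flows}, Bull. Soc. Math. France 146 (2018).

\bibitem[AMY]{AMY} A. Avila, C. Matheus, J.-C. Yoccoz, \emph{Zorich conjecture for hyperelliptic Rauzy--Veech groups}, Math. Ann. 370 (2018).

\bibitem[BS]{BS} A. Bufetov, B. Solomyak, \emph{H\"older regularity for the spectrum of translation flows}, J. \'Ec. polytech. Math. 8 (2021).

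\bibitem[CE]{CE} J. Chaika, A. Eskin, \emph{Self-joinings for 3-IETs}, J. Eur. Math. Soc. 23 (2021); arXiv:1805.11167.

\bibitem[D]{D} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem[dJ]{dJ} A. del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math. 44 (1983).

\bibitem[FHZ]{FHZ} S. Ferenczi, C. Holton, L. Zamboni, \emph{Joinings of three-interval exchange transformations}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem[F1]{F1} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002), 1--103.

\bibitem[F2]{F2} G. Forni, \emph{Twisted translation flows and effective weak mixing}, J. Eur. Math. Soc. 24 (2022).

\bibitem[GHR]{GHR} E. Glasner, B. Host, D. Rudolph, \emph{Simple systems and their higher order self joinings}, Israel J. Math. 78 (1992).

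\bibitem[G]{G} R. Guti\'errez-Romo, \emph{Classification of Rauzy--Veech groups: proof of the Zorich conjecture}, Invent. Math. 215 (2019).

\bibitem[JRS]{JRS} A. del Junco, M. Rahe, L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math. 37 (1980).

\bibitem[JR]{JR} A. del Junco, D. Rudolph, \emph{A rank-one, rigid, simple, prime map}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[KS]{KS} A. Katok, A. Stepin, \emph{Approximations in ergodic theory}, Russian Math. Surveys 22 (1967).

\bibitem[M]{M} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982), 169--200.

\bibitem[V1]{V1} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982), 201--242.

\bibitem[V2]{V2} W. Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. 94 (1982).

\bibitem[V3]{V3} W. Veech, \emph{The metric theory of interval exchange transformations. I}, Amer. J. Math. 106 (1984).

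\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Interval exchange maps and translation surfaces}, Clay Math. Proc. 10 (2010), 1--69.

\end{thebibliography}

\end{document}
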